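\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[The Laplacian flow through singularities]{Topology change and non-uniqueness through singularities of the Laplacian flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine which ${\rm SU}(3)$-invariant closed $G_2$-cones are asymptotic cones of invariant Laplacian expanders on $\Lambda^2_-\CP^2$. This confirms a conjecture of Haskins, Juneman and Nordstr\"om \cite{HJN}. By a scale-invariant $C^0$ perturbation argument, we then construct a Laplacian flow on a compact $7$-manifold which forms a conical singularity and has two smooth continuations, on manifolds with different second Betti numbers.
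\end{abstract}

\maketitle

\section{Introduction}

As a parabolic approach to metrics with holonomy $G_2$, Bryant \cite{Bry06} proposed to deform a closed $G_2$-structure on a $7$-manifold $M$ by the Laplacian flow
\begin{equation}\label{flow}
\left\{\begin{aligned}
\partial_t\varphi(t)&=\Delta_{\varphi(t)}\varphi(t),\\
d\varphi(t)&=0.
\end{aligned}\right.
\end{equation}
When $M$ is compact, this flow increases Hitchin's volume functional \cite{Hit00} and is stationary exactly at torsion-free structures. Short-time existence and uniqueness for smooth data are due to Bryant and Xu \cite{BX11}, and Khan \cite{Kha26} extended them to asymptotically conical (AC) manifolds. Lotay and Wei characterized finite-time singularities by curvature blow-up \cite{LW17} and showed that torsion-free structures are stable \cite{LW19}. Recently, C.~Li and Y.~Li \cite{LL26} obtained this stability for perturbations which are small only in $C^0$.

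It is natural to ask what the flow does after a singularity. The simplest models are AC solitons: a shrinker flows into its asymptotic cone, and an expander flows out of it. The ${\rm SU}(3)$-invariant closed cones over the flag manifold $\F={\rm SU}(3)/T^2$ are described by triples $(c_1,c_2,c_3)$ of positive numbers, the sizes of the fibres of the three $S^2$-fibrations $\F\to\CP^2$. Filling in the $i$-th fibration gives a resolution $N_i\cong\Lambda^2_-\CP^2$ of the cone. Haskins and Nordstr\"om \cite{HN} found an explicit shrinker on $N_1$ with cone $(1,\frac12,\frac12)$. Haskins, Juneman and Nordstr\"om \cite{HJN} classified the expanders on $N_1$ with an additional $\mathbb Z_2$-symmetry. Their cones are those with $c_1<c_2=c_3$, so none of them continues this shrinker on $N_1$. They proposed the following.
\begin{quote}
{\bf Conjecture:} {\it The cone of the explicit shrinker on $N_1$ is the asymptotic cone of complete ${\rm SU}(3)$-invariant expanders, which live on the other two resolutions $N_2$ and $N_3$.}
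\end{quote}
As they point out, the flow would then perform the $G_2$ conifold transition of Atiyah and Witten \cite{AW02}.

In this paper, we first prove the conjecture by finding all the cones which occur. The word ``invariant'' refers to the ansatz \eqref{ansatz} below.

\begin{theorem}\label{thm1.1}
Let $\cC$ be the invariant closed $G_2$-cone with parameters $(c_1,c_2,c_3)$. Then $N_i$ carries a complete invariant gradient expander asymptotic to $\cC$ if and only if
$$c_i<\max\{c_1,c_2,c_3\}.$$
In particular, the cone $(1,\frac12,\frac12)$ has expanders on $N_2$ and on $N_3$.
\end{theorem}

Next we realize the transition on compact manifolds. A {\it closed $G_2$-conifold} $(M_0,\varphi_0)$ is a compact space with a point $o$ and a closed $G_2$-structure on the manifold $M_0^\circ=M_0\setminus\{o\}$ which is asymptotic to a cone at $o$. A smooth solution of \eqref{flow} on a compact manifold $M$, defined for small $t>0$ or for small $t<0$, {\it attains} $(M_0,\varphi_0)$ if two conditions hold as $t\to0$. First, $(M,g(t))\to M_0$ in the Gromov--Hausdorff sense. Second, $j^*\varphi(t)\to\varphi_0$ in $C^\infty_{\rm loc}$ for some open embedding $j:M_0^\circ\to M$.

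\begin{theorem}\label{thm1.2}
There are compact $7$-manifolds $M_1,M_2,M_3$ with
$$b_2(M_1)=b_2(M_2)+1=b_2(M_3)+1$$
and the following property. For each $i$, there are a Laplacian flow on $M_i\times[-T,0)$ and Laplacian flows on $M_k\times(0,T]$ for both $k\neq i$, all attaining the same closed $G_2$-conifold. As $t\to0$, the forms $|t|^{-3/2}\varphi(t)$ converge, in the pointed smooth sense, to the shrinker on $N_i$ and to expanders on $N_k$ respectively.
\end{theorem}

Taking $i=2$ and $i=1$, we obtain the following.

\begin{corollary}
A Laplacian flow with smooth initial value on a compact manifold can have two continuations past its first singular time on non-homeomorphic manifolds. Across a singularity, $b_2$ can increase, decrease or remain unchanged.
\end{corollary}

The initial values are specially chosen, and we make no claim that these transitions are stable.

The analytic idea for Theorem \ref{thm1.2} is taken from \cite{LL26}; see also Koch and Lamm \cite{KL12}. For an exact perturbation $\theta$, the nonlinear part of the gauged flow is $dF$ with $F$ of size $|\theta||\nabla\theta|$. Hence estimates close in scale-invariant norms, where the $i$-th derivative has the weight $t^{i/2}$. This is what is needed near a cone point, where the curvature is unbounded. We replace $\sqrt t$ by a scale $\rho\approx r+\sqrt{|t|}$, and the fixed background by a soliton.

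For the Ricci flow, matching shrinkers and expanders appear in \cite{FIK03,AK22}, and \cite{AK22} uses them to exhibit non-uniqueness. Gianniotis and Schulze \cite{GS18} glued expanders into compact manifolds, and Stolarski \cite{Sto22} glued in shrinkers by adjusting finitely many unstable modes. Our gluing follows the same general plan.

The paper is arranged as follows. Section \ref{section2} collects facts on $G_2$-structures and solitons. Section \ref{section3} contains the estimates for the invariant expander equation. In Section \ref{section4}, we derive the equation for the perturbation and solve its linear part. The two theorems are proved in Section \ref{section5}.

\medskip
{\bf Declaration of AI}. This paper, including its proofs, was produced by an AI system.

\section{$G_2$-structures}\label{section2}

In this section, we recall what we need from \cite{Bry06,CS02,HN}.

A $G_2$-structure is a positive $3$-form $\varphi$, that is, one which is pointwise equivalent to
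$$e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.$$
It determines a metric $g$, an orientation, and splittings $\Omega^2=\Omega^2_7\oplus\Omega^2_{14}$ and $\Omega^3=\Omega^3_1\oplus\Omega^3_7\oplus\Omega^3_{27}$, with projections $\pi_l$. The space $\Omega^2_7$ consists of the forms $V\lrcorner\varphi$, and $*(\beta\wedge\varphi)=2\pi_7\beta-\pi_{14}\beta$ for $\beta\in\Omega^2$. The derivative of $\varphi\mapsto *_\varphi\varphi$ is
\begin{equation}\label{linear}
\theta\longmapsto *\left(\tfrac43\pi_1\theta+\pi_7\theta-\pi_{27}\theta\right).
\end{equation}
We write $\tau(\varphi)=d^*_\varphi\varphi$, so that \eqref{flow} reads $\partial_t\varphi=d\tau(\varphi)$. We write $\triangle={\rm tr}_g\nabla^2$ and $\Box=\partial_t-\triangle$.

A {\it soliton} is a closed $G_2$-structure $\varphi_N$ on a manifold $N$ with
$$\Delta_{\varphi_N}\varphi_N=\lambda\varphi_N+\mathcal L_X\varphi_N.$$
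It is an expander if $\lambda>0$ and a shrinker if $\lambda<0$. By scaling, $|\lambda|$ can be given any positive value. Let $(\cC,\varphi_\cC)$ be a closed $G_2$-cone with compact link and radius function $r$. We say that the soliton is {\it asymptotic to $\cC$} if the complement of a compact set is identified with $\{r>R\}\subset\cC$ so that
\begin{equation}\label{AC}
X=-\tfrac{\lambda}{3}r\partial_r,\qquad |\nabla^k(\varphi_N-\varphi_\cC)|=O(r^{-2-k})\quad\text{for all }k\geq0.
\end{equation}

On $\F$ there are invariant $2$-forms $\omega_1,\omega_2,\omega_3$ and an invariant $3$-form $\Theta$ with $d\omega_i=\frac12\Theta$. For positive functions $f_i(s)$, consider
\begin{equation}\label{ansatz}
\varphi=\sum_i f_i^2\,\omega_i\wedge ds+f_1f_2f_3\,\Theta,\qquad X=u(s)\partial_s .
\end{equation}
Put $a_i=f_i^2$, $\bar a=\sum a_i$ and $v=f_1f_2f_3$. We use the following facts from \cite{CS02,HN}. The form $\varphi$ is positive, and $s$ is arclength normal to the orbits. It is closed if and only if $v'=\bar a/2$, and then
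$$\tau(\varphi)=\sum_i\tau_i\omega_i,\qquad \tau_i=a_i'+\frac{a_i}{v}(2a_i-\bar a).$$
It extends smoothly to $N_1$ across $s=0$ if and only if the $f_i$ extend smoothly with
\begin{equation}\label{smooth}
f_1(-s)=-f_1(s),\quad f_1'(0)=1,\quad f_2(-s)=f_3(s),\quad f_2(0)>0.
\end{equation}
The conditions for $N_2$ and $N_3$ are obtained by permuting the indices. The closed cones are $f_i=c_ir$, $r=s$, with $6c_1c_2c_3=\sum c_i^2$. There is exactly one for each ratio $[c_1:c_2:c_3]$, and $\varphi_\cC=d\sum\frac13c_i^2r^3\omega_i$.

Set $q_i=\tau_i-ua_i$ and $h_i=q_i/a_i$. The soliton equation says $d\sum q_i\omega_i=\lambda\varphi$. Since $\sum\tau_i/a_i=0$, it is equivalent to $u=-\frac13\sum h_i$ together with
\begin{equation}\label{ode}
(\log a_i)'=\frac{\bar a-2a_i}{v}+h_i-\frac13\sum_jh_j,\qquad q_i'=\lambda a_i,\qquad \sum_iq_i=2\lambda v.
\end{equation}
The first equations imply $v'=\bar a/2$, so the last one only has to be imposed initially. The shrinker of \cite{HN} is
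$$f_1=s,\qquad f_2=f_3=\sqrt{1+s^2/4},\qquad u=\frac{3s}4+\frac{4s}{4+s^2},\qquad\lambda=-\frac94 .$$
It satisfies \eqref{AC} with cone $(1,\frac12,\frac12)$, where $r=s+O(s^{-1})$ is defined by $X(r)=\frac34r$.

\section{Estimate for the soliton equation}\label{section3}

In this section, we study the expanders which close smoothly on $N_1$.

\begin{lemma}\label{lem3.1}
For $b>0$ and $p,\lambda\in\R$, there is a unique solution of \eqref{ode} and \eqref{smooth} near $s=0$ with
$$f_2(0)=b,\qquad q_1(0)=0,\qquad q_2(0)=-q_3(0)=p.$$
It is a smooth gradient soliton and depends continuously on $(b,p,\lambda)$. Every smooth invariant soliton on $N_1$ arises in this way.
\end{lemma}

\begin{proof}
This is the local family of \cite{HN}; we recall the argument in our parameters. Let $y=f_2f_3$ and $\vartheta=\log(f_2/f_3)$. Then
\begin{equation}\label{y}
(\log y)'=\frac{f_1}{y}+\frac{h_2+h_3-2h_1}{6},\qquad \vartheta'=-\frac{2\sinh\vartheta}{f_1}+\frac{h_2-h_3}2,
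\end{equation}
and $(f_1y)'=\frac12f_1^2+y\cosh\vartheta$. In the variables
$$Y=(f_1/s,\ \vartheta,\ q_1/s^2,\ y,\ q_2,\ q_3,\ \lambda)$$
we get an analytic system $sY'=\mathcal F(s,Y)$. At $Y_0=(1,0,0,b^2,p,-p,\lambda)$ we have $\mathcal F(0,Y_0)=0$, and the eigenvalues of $D_Y\mathcal F(0,Y_0)$ lie in $\{0,-1,-2\}$. When no eigenvalue is a positive integer, such a system has a unique smooth solution with $Y(0)=Y_0$, which is analytic and continuous in $Y_0$; see \cite[Theorem 4.7]{FH17}. By uniqueness, the solution is fixed by the symmetry
$$(s,f_1,f_2,f_3,q_1,q_2,q_3)\mapsto(-s,-f_1,f_3,f_2,-q_1,-q_3,-q_2).$$
This gives \eqref{smooth} and shows that $u$ is odd, so $X$ is a smooth gradient. Conversely, for a smooth soliton the form $\sum q_i\omega_i=\tau-X\lrcorner\varphi$ is bounded near $s=0$. Hence $q_1(0)=0$, and $q_2(0)+q_3(0)=0$ by \eqref{ode}.
\end{proof}

From now on $\lambda=1$. Exchanging the indices $2$ and $3$ changes the sign of $p$, so we assume $p\geq0$. We use $q=q_2$ as the independent variable, write a dot for $d/dq$, and let $(p,q_*)$ be the maximal interval of existence. For $j\in\{1,3\}$, define
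$$\xi_j=\frac{q_j}{q},\qquad\eta_j=\frac{a_j}{a_2}=\dot q_j,\qquad m=\eta_1\eta_3,\qquad\kappa=\frac{q}{a_2^2}=q\,m^{2/3}v^{-4/3}.$$
Then \eqref{ode} becomes
\begin{equation}\label{sys}
\dot\xi_j=\frac{\eta_j-\xi_j}{q},\qquad \dot\eta_j=\frac{2\eta_j(1-\eta_j)}{v}-\kappa(\eta_j-\xi_j),
\end{equation}
with $2v=q(1+\xi_1+\xi_3)$ and $2\dot v=1+\eta_1+\eta_3$. The main quantity is
$$\Pi=\xi_1\xi_3^+,\qquad\text{where }\xi^+=\max\{\xi,0\}.$$

\begin{lemma}\label{lem3.2}
We have $0<\xi_1<\eta_1<1$. If $p>0$ then $-1<\xi_3<\eta_3<1$, and if $p=0$ then $\xi_3=\eta_3=1$. Thus $\xi_1$, $\xi_3$ and $\Pi$ are nondecreasing. The limit $\Pi_*(b,p)$ of $\Pi$ as $q\to q_*$ satisfies
\begin{equation}\label{uniform}
0\leq\Pi_*-\Pi\leq108\,v^{-2/3}.
\end{equation}
\end{lemma}

\begin{proof}
For small $s$, we have $\eta_1\sim s^2/b^2$ and $\xi_1\sim s^3/(3p+3b^2s)$. If $p>0$, then $\xi_3\to-1$ as $s\to0$, and $\vartheta'(0)=p/(3b^2)>0$. So the inequalities $\xi_j<\eta_j<1$ hold initially. By \eqref{sys}, $\dot\eta_j>\dot\xi_j$ where $\xi_j=\eta_j<1$, and $\dot\eta_j<0$ where $\xi_j<\eta_j=1$. The set $\{\xi_j=\eta_j=1\}$ is invariant, so it cannot be reached. Hence the inequalities persist. If $p=0$, then $f_2=f_3$ and $q_2=q_3$ by uniqueness. The lower bounds for $\xi_j$ follow from $q_1>0$ and $q_2+q_3>0$. In particular,
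\begin{equation}\label{qv}
\tfrac12\leq\dot v\leq\tfrac32,\qquad \tfrac23v\leq q\leq p+2v.
\end{equation}

For $\{j,k\}=\{1,3\}$, let $Y_j=\eta_k(\eta_j-\xi_j^+)$, so that $0\leq Y_j\leq m\leq1$. By \eqref{sys} and \eqref{qv}, almost everywhere
$$\dot Y_j\leq\frac{2Y_j}{v}+\frac{2m}{v}-\kappa Y_j\leq\frac{m^{2/3}}{v}\left(4-\tfrac23v^{2/3}Y_j\right).$$
Where $v^{2/3}Y_j\geq12$, we have $v\geq1$ and $m^{2/3}\geq Y_j^{2/3}\geq5v^{-4/9}$. There
$$\frac{d}{dq}\log(v^{2/3}Y_j)\leq\frac1v-\frac13m^{2/3}v^{-1/3}\leq\frac1v-\frac53v^{-7/9}<0.$$
Since $v^{2/3}Y_j\to0$ as $s\to0$, we conclude that
\begin{equation}\label{Y}
Y_j\leq12\,v^{-2/3}.
\end{equation}
Therefore $\dot\Pi\leq(Y_1+Y_3)/q\leq36v^{-5/3}\leq72v^{-5/3}\dot v$. Integration gives \eqref{uniform}.
\end{proof}

Let $U=\{(b,p):b>0,\ p\geq0,\ \Pi_*>0\}$. On $U$, put $\ell_j=\lim_{q\to q_*}\xi_j\in(0,1]$. Note that $(b,0)\in U$ and $\ell_3(b,0)=1$.

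\begin{lemma}\label{lem3.3}
The function $\Pi_*$ is continuous on $(0,\infty)\times[0,\infty)$, and $\ell_1,\ell_3$ are continuous on $U$. For $(b,p)\in U$, the expander is complete and asymptotic to the cone with $[c_1^2:c_2^2:c_3^2]=[\ell_1:1:\ell_3]$. Moreover, $\ell_1<1$.
\end{lemma}

\begin{proof}
If $q_*=\infty$, then $v\to\infty$. Continuity of $\Pi_*$ at $(b,p)$ then follows from \eqref{uniform} and continuous dependence on bounded intervals.

Suppose that $q_*<\infty$. Since $\xi_1>0$, we have
\begin{equation}\label{eta1}
\frac{d}{dq}\log\eta_1\geq\frac{2(1-\eta_1)}{v}-q\,v^{-4/3}.
\end{equation}
The right sides of \eqref{sys} are bounded near $q_*$, and $\eta_1$ stays away from $0$ there. So $\eta_3\to0$, and $\xi_3\leq0$ throughout. With $\zeta=\eta_3^{1/3}$ in place of $\eta_3$, the system is smooth across $\zeta=0$:
$$\dot\zeta=\frac{2\zeta(1-\zeta^3)}{3v}-\frac{q\,\eta_1^{2/3}}{3v^{4/3}}(\zeta^3-\xi_3).$$
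The set $\{\zeta=\xi_3=0\}$ is invariant, so $\xi_3(q_*)<0$ and $\dot\zeta(q_*)<0$. Nearby solutions therefore also reach $\zeta=0$, and $\Pi_*=0$ near $(b,p)$. Thus $\Pi_*$ is continuous, and $q_*=\infty$ on $U$. The functions $\ell_j$ are positive and lower semicontinuous on $U$, and their product is continuous. Hence both are continuous.

Now fix $(b,p)\in U$ and let $q$ be large. Put $\epsilon=q^{-2/3}$, $D=q\,d/dq$ and $w_j=(\eta_j-\xi_j)/\epsilon$. By \eqref{Y}, $w=(w_1,w_3)$ is bounded. We have
$$D\xi_j=\epsilon w_j,\qquad\epsilon Dw_j=\frac{2q}{v}\eta_j(1-\eta_j)-\left(H+\frac\epsilon3\right)w_j,\qquad H=(q/v)^{4/3}m^{2/3}.$$
Here $H$ has a positive limit. The right side of the second equation is a smooth function of $(\epsilon,\xi,w)$ whose $w$-derivative is $-H\,{\rm Id}+O(\epsilon)$. If $w,\dots,D^{k-1}w$ are bounded, then differentiating $k$ times gives
$$\epsilon D(D^kw)=(-H+O(\epsilon))D^kw+O(1),$$
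so $D^kw$ is bounded too. Hence $\xi_j-\ell_j$ and $\eta_j-\ell_j$ are $O(\epsilon)$, together with all their $D$-derivatives. In the same sense,
$$X(\log q)=-\tfrac13\left(1+\xi_1/\eta_1+\xi_3/\eta_3\right)=-1+O(\epsilon).$$
So there is a function $r$ with $X(r)=-r/3$ and $q_i=\frac13c_i^2r^3(1+O(r^{-2}))$, again with all derivatives. Since $\varphi=d\sum q_i\omega_i$, this proves \eqref{AC}, and completeness follows.

Finally, let $z=(\eta_1-\xi_1)/(1-\xi_1)\in(0,1)$. Then $D\log(1-\xi_1)=-z$, and
$$Dz\leq\frac{2q}v-\frac H\epsilon z-z+z^2\leq4-\frac H\epsilon z.$$
Thus $z=O(\epsilon)$, which is integrable with respect to $dq/q$. Hence $\ell_1<1$.
\end{proof}

It remains to understand the boundary of the parameter domain.

\begin{lemma}\label{lem3.4}
\begin{itemize}
\item[(a)] $\Pi_*(b,p)\to0$ as $b+p\to\infty$.
\item[(b)] If $(b,p)\in U$ and $b\leq\frac12$, then $p<21b$.
\item[(c)] $\ell_1(b,p)\to1$ as $b\to0$, uniformly for $(b,p)\in U$.
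\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume $(b,p)\in U$. By \eqref{uniform}, it is enough to show that $\xi_1\to0$ at any fixed level $v=v_0$. Since $q_1\leq2v$, we have $\xi_1\leq2v_0/p$ there. So we may assume that $p$ is bounded and $b\to\infty$. The function $k=\eta_1/v^2$ starts at $b^{-6}$, and
$$\frac{d}{dq}\log k\leq\frac{1-\eta_3}{v},\qquad\frac{d}{dq}(1-\eta_3)\leq2\kappa\leq2qk^{2/3}.$$
While $v\leq v_0$ and $k\leq2b^{-6}$, these give $1-\eta_3\leq Cb^{-4}v$ and $\log(b^6k)\leq Cb^{-4}$. For large $b$, the bound $k\leq2b^{-6}$ therefore persists up to $v=v_0$. Thus $\xi_1\leq\eta_1\leq2b^{-6}v_0^2$.

(b) Let $\sigma=f_2f_3/f_1=v/a_1$. While $q_3\leq0$, we have
$$h_2+h_3\leq\frac{q_2+q_3}{a_2}\leq\frac{2v}{a_2}=\frac{2a_3}{\sigma}.$$
Using also $h_1,h_2\geq0$, $a_1\leq a_2$ and $a_2+a_3\geq2y$, we get from \eqref{ode} and \eqref{y} that
$$(\log y)'\leq\frac{1+a_3/3}{\sigma},\qquad\sigma'\leq\frac32+\frac23a_3-\frac{\sigma^2}{y},\qquad a_3'\leq2\sigma+\frac23q_3.$$
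Suppose that $p\geq21b$. As long as $s\leq3b$ and $a_3\leq2b^2$, we have $q_3\leq-p+6b^3\leq-19b$, and hence
\begin{equation}\label{three}
(\log y)'\leq\frac{5}{4\sigma},\qquad\sigma'\leq2-\frac{\sigma^2}y,\qquad a_3'\leq2\sigma-12b.
\end{equation}
Initially $y=b^2$ and $1/\sigma=0$, and always $a_3\leq y$. While $\sigma\geq3b$ and $y\leq2b^2$, we have $\sigma'\leq-\sigma^2/(2y)$. It follows that
$$\left(\frac1y+\frac5{4\sigma^2}\right)'\geq0,\qquad\left(\frac1\sigma\right)'\geq\frac1{4b^2}.$$
The first inequality keeps $y\leq\frac{36}{31}b^2$. By the second, $\sigma$ reaches $3b$ at some $s_1\leq4b/3$, and $a_3(s_1)<2b^2$. On $[s_1,s_1+b]$, \eqref{three} then gives $\sigma\leq5b$ and $a_3'\leq-2b$. So $a_3$ reaches zero, which contradicts completeness.

(c) After dividing lengths by $b$, we get the solution of Lemma \ref{lem3.1} with parameters $(1,p/b,b^2)$. By (b), these lie in the compact set $\{1\}\times[0,21]\times[0,\frac14]$. Hence there are uniform constants $s_0,C>0$ such that at $s=bs_0$
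$$\eta_1\geq C^{-1},\qquad C^{-1}b^3\leq v\leq Cb^3.$$
Since $q\leq21b+2v$, the integral of $qv^{-4/3}$ from this point up to $v=1$ is uniformly bounded. By \eqref{eta1}, $\eta_1$ has a uniform positive lower bound on this range.

Fix $\varepsilon>0$ and let $b$ be small. For $b^2\leq v\leq b^{1/2}$ we have $qv^{-1/3}\leq23b^{1/3}\leq\varepsilon$. There \eqref{eta1} gives
$$\frac{d\log\eta_1}{d\log v}\geq\frac23\varepsilon\qquad\text{whenever }\eta_1\leq1-\varepsilon.$$
As $\log v$ increases by $|\log b|$ between $v=b^2$ and $v=b$, we get $\eta_1\geq1-\varepsilon$ for $b\leq v\leq b^{1/2}$. Now $q\leq23b$ at $v=b$, and $q\geq\frac23b^{1/2}$ at $v=b^{1/2}$. At the latter point $q_1\geq(1-\varepsilon)(q-23b)$, so $\ell_1\geq\xi_1\geq1-2\varepsilon$.
\end{proof}

\section{Estimate for a heat equation}\label{section4}

In this section, we glue a soliton into a conifold and study the equation for the correction term.

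Let $(M_0,\varphi_0)$ be a closed $G_2$-conifold which is {\it exactly conical}: a punctured neighbourhood of $o$ is isomorphic to $\{r<10\}\subset\cC$. Extend $r$ smoothly to $M_0^\circ$, with $r\geq10$ elsewhere. Let $(N,\varphi_N,X)$ be a soliton asymptotic to $\cC$, scaled so that $\lambda=\pm\frac32$. Let $\Phi_t$ be the flow of $\mp X$ for time $-\log|t|$. Then
$$\varphi_N(t)=|t|^{3/2}\Phi_t^*\varphi_N,\qquad\pm t>0,$$
solves \eqref{flow}. The flow of $X$ extends the identification in \eqref{AC} to an open embedding $\cC\subset N$, on which $\Phi_t$ is the dilation by $|t|^{-1/2}$. We put $r=0$ on $N\setminus\cC$. After enlarging $R$,
$$|\nabla^k(\varphi_N(t)-\varphi_\cC)|\leq C_k|t|r^{-2-k}\qquad\text{for }r\geq R\sqrt{|t|}.$$
By this and \eqref{flow}, $\varphi_N(t)$ is smooth up to $t=0$ on $\cC$.

Let $M$ be the union of $M_0^\circ$ and $\{r<10\}\subset N$ along $\{0<r<10\}$. It is a compact manifold. Let $\chi_a$ denote a cutoff function equal to $1$ for $r\leq a$ and to $0$ for $r\geq a+1$. Define $\hat\varphi(t)=\varphi_N(t)$ on $\{r\leq8\}$, and on $\{r\geq7\}$ define
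$$\hat\varphi(t)=\varphi_0+dB(t),\qquad B(t)=\chi_8\int_0^t\tau(\varphi_N(t'))\,dt'+(1-\chi_8)\,t\,\tau(\varphi_0).$$
The definitions agree on the overlap, and $\hat\varphi(t)$ is a closed $G_2$-structure for $0<\pm t\leq T_0$. We take $R\sqrt{T_0}<1$. The form $e=\tau(\hat\varphi)-\partial_tB$ extends by zero over $\{r\leq8\}$. It is smooth up to $t=0$, it vanishes at $t=0$, and
\begin{equation}\label{approx}
\partial_t\hat\varphi=d\tau(\hat\varphi)-de.
\end{equation}

Choose a smooth function $\rho_1\geq1$ on $N$ which equals $r$ for $r\geq R$. Put $\rho=\sqrt{|t|}\,\rho_1\circ\Phi_t$ on $N$. On $M$, use this function where $r<10$, and $\rho=r$ elsewhere. Then $\rho$ is comparable to $r+\sqrt{|t|}$, and
\begin{equation}\label{rho}
\rho^2\geq|t|,\qquad|\nabla\rho|+\rho|\nabla^2\rho|+\rho|\partial_t\rho|\leq C.
\end{equation}
Here and below, all norms and operators are those of $\hat\varphi(t)$, or of $\varphi_N(t)$ when we work on $N$. Let $P(x,t)$ be the parabolic cylinder of radius $\varepsilon_0\rho(x,t)$ about $(x,t)$, cut off at the ends of the time interval. If $\varepsilon_0$ is small, then after rescaling these cylinders to unit size, the backgrounds are uniformly bounded in every $C^k$ in suitable charts.

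Fix $\alpha\in(0,1)$. On $M\times I$ we use the norms
\begin{align*}
\|A\|_{0;\gamma}&=\sup_{(x,t)}\rho^{-\gamma}\left(|A|+\rho^\alpha[A]_{\alpha,P(x,t)}\right),\\
\|\beta\|_{2;\gamma}&=\sum_{i=0}^2\|\nabla^i\beta\|_{0;\gamma-i}+\|\partial_t\beta\|_{0;\gamma-2},
\end{align*}
where $[\,\cdot\,]_\alpha$ is the parabolic H\"older seminorm. On a single time slice we omit the time derivative. On $M_0^\circ$ we use $\varphi_0$ and $\rho=r$.

For a $2$-form $\beta$, let $\theta=d\beta$. Write $\pi_1\theta=\phi\,\hat\varphi$ and $\pi_7\theta=*(\varsigma\wedge\hat\varphi)$, and define a vector field $V$ by
$$V\lrcorner\hat\varphi=\tfrac73\nabla\phi\lrcorner\hat\varphi+6\pi_7d\varsigma.$$
The following is a version of the DeTurck gauge of \cite{BX11} for the potential $\beta$:
\begin{equation}\label{gauge}
\partial_t\beta=\tau(\hat\varphi+\theta)-\tau(\hat\varphi)+V\lrcorner(\hat\varphi+\theta)-2d\varsigma-dd^*\beta+e.
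\end{equation}
By \eqref{approx}, if $\beta$ solves \eqref{gauge}, then $\tilde\varphi=\hat\varphi+\theta$ solves
\begin{equation}\label{deturck}
\partial_t\tilde\varphi=\Delta_{\tilde\varphi}\tilde\varphi+\mathcal L_V\tilde\varphi.
\end{equation}
The next lemma corresponds to \cite[Lemma 3.1]{LL26}.

\begin{lemma}\label{lem4.1}
Equation \eqref{gauge} has the form $\partial_t\beta=L\beta+F(\beta)+e$, where
$$L\beta=\triangle\beta+\tau(\hat\varphi)*\nabla\beta+{\rm Rm}*\beta$$
is determined naturally by $\hat\varphi$, and $F(0)=0$. If $\gamma\geq4$ and $\|\beta_1\|_{2;\gamma},\|\beta_2\|_{2;\gamma}$ are small, then
\begin{equation}\label{quad}
\|F(\beta_1)-F(\beta_2)\|_{0;\gamma+1}\leq C\left(\|\beta_1\|_{2;\gamma}+\|\beta_2\|_{2;\gamma}\right)\|\beta_1-\beta_2\|_{2;\gamma},
\end{equation}
with $C$ independent of $I$.
\end{lemma}

\begin{proof}
By \eqref{linear}, the derivative of $\tau$ in the direction $\theta$ is
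$$d^*\left(\tfrac73\pi_1\theta+2\pi_7\theta-\theta\right)+\tau(\hat\varphi)*\theta.$$
Moreover,
$$d^*\pi_1\theta=-\nabla\phi\lrcorner\hat\varphi+\phi\,\tau(\hat\varphi),\qquad d^*\pi_7\theta=-*(d\varsigma\wedge\hat\varphi)=d\varsigma-3\pi_7d\varsigma.$$
So the linear part of \eqref{gauge} is $-d^*d\beta-dd^*\beta+\tau(\hat\varphi)*d\beta$, and the Weitzenb\"ock formula gives $L$.

The form $\tau(\hat\varphi+\theta)$ is linear in $\nabla(\hat\varphi+\theta)$, with coefficients depending smoothly on $\theta$. Hence
$$F=A_1(\theta)*\theta*\nabla\theta+A_2(\theta)*\theta*\theta*\nabla\hat\varphi$$
with $A_1,A_2$ smooth near $0$. Since $\nabla\hat\varphi$ has weight $-1$, the product rule for H\"older norms gives \eqref{quad} with the weight $2\gamma-3$ on the left. Finally, $2\gamma-3\geq\gamma+1$ and $\rho$ is bounded on $M$.
\end{proof}

Suppose that $(\partial_t-L)\beta=f$. As $|\tau|^2+|{\rm Rm}|+|\partial_tg|\leq C\rho^{-2}$, we have
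\begin{equation}\label{sub}
\Box|\beta|^2\leq C_0\rho^{-2}|\beta|^2+\rho^2|f|^2,
\end{equation}
where $C_0$ depends only on the background. The Schauder estimates \cite{LSU} on the rescaled cylinders give, with $C$ independent of $I$,
\begin{equation}\label{schauder}
\|\beta\|_{2;\gamma}\leq C\left(\sup\rho^{-\gamma}|\beta|+\|f\|_{0;\gamma-2}+\|\beta(\min I)\|_{2;\gamma}\right).
\end{equation}
We fix $\gamma\geq\max\{4,2C_0+2\}$, and constants may depend on $\gamma$. With such a large weight, no stability of the expander is needed.

\begin{lemma}\label{lem4.2}
Let $N$ be an expander and $I=[t_0,T]\subset(0,T_0]$. Every solution of $(\partial_t-L)\beta=f$ on $M\times I$ satisfies
$$\|\beta\|_{2;\gamma}\leq C\left(\|\beta(t_0)\|_{2;\gamma}+\|f\|_{0;\gamma+1}\right),$$
with $C$ independent of $t_0$ and $T$.
\end{lemma}

\begin{proof}
Let $w=(\rho^2+At)^\gamma$. By \eqref{rho}, if $A$ is large, then
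$$\Box w\geq\gamma(A-C\gamma)(\rho^2+At)^{\gamma-1}\geq\frac{\gamma(A-C\gamma)}{1+A}\rho^{-2}w\geq\frac\gamma2\rho^{-2}w.$$
Thus $(\Box-C_0\rho^{-2})w\geq\rho^{2\gamma-2}$, and $w$ is comparable to $\rho^{2\gamma}$. By \eqref{sub} and the maximum principle, $\sup\rho^{-\gamma}|\beta|$ is bounded by the right side of the claimed estimate. Now apply \eqref{schauder}.
\end{proof}

For a shrinker, the initial value has to be chosen.

\begin{lemma}\label{lem4.3}
Let $N$ be a shrinker and $I=[-T,0)$ with $T$ small. There is a linear operator $\mathcal P$ on $2$-forms on $M\times I$ with
$$(\partial_t-L)\mathcal Pf=f,\qquad\|\mathcal Pf\|_{2;\gamma}\leq C\|f\|_{0;\gamma+1},$$
where $C$ is independent of $T$.
\end{lemma}

\begin{proof}
{\it Step 1.} We first work on $N\times[-1,0)$. Let $\nu=\gamma+1$ and $t_k=-4^{-k}$. Let $\mathcal B_t$ be the Banach space of continuous $2$-forms on $N$ with the norm $\sup\rho^{-\nu}|\beta|$ at time $t$. The map $\beta\mapsto|t|^{-1-\nu/2}(\Phi_t^{-1})^*\beta$ identifies $\mathcal B_t$ isometrically with $\mathcal B=\mathcal B_{-1}$. By \eqref{sub} and the barrier $e^{Ct}\rho^{2\nu}$, the equation $\partial_t\beta=L\beta$ has bounded evolution operators between these spaces on compact time intervals. By self-similarity, the evolution from $t_k$ to $t_{k+1}$ is one operator $S$ on $\mathcal B$, independent of $k$.

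We claim that the essential spectral radius of $S$ is at most $1$. Let $\beta$ solve the homogeneous equation with $\|\beta(-1)\|_{\mathcal B}\leq1$. On $\{r\geq R\}\times[-1,t_k]$ we have $|\beta|\leq C_kr^\nu$, so $\Box|\beta|^2\leq C_kr^{2\nu-2}$. Comparison with $r^{2\nu}+C_k'e^{Ct}r^{2\nu-2}$ shows that $|\beta(t_k)|\leq2r^\nu$ for $r\geq R_k$, where $R_k$ does not depend on $\beta$. The map $\beta(-1)\mapsto\chi_{R_k}\beta(t_k)$ is compact by interior regularity. So every $S^k$ is within distance $2$ of a compact operator, and the claim follows.

The spectrum of $S$ outside the unit disc is therefore discrete. Choose $\mu\in(1,\sqrt2)$ such that the circle of radius $\mu$ misses it. Let $S_-$ and $S_+$ be the parts of $S$ inside and outside this circle, with spectral projections $E_-$ and $E_+$.

{\it Step 2.} Suppose that $\|f\|_{0;\nu}\leq1$ and that $f$ is supported in $\{r\leq5\}$. Extend $f$ by zero to $t<-T$. Let $y_k\in\mathcal B$ be the value at $t_{k+1}$ of the solution of $(\partial_t-L)\beta=f$ which vanishes at $t_k$. By Duhamel's formula, $\|y_k\|\leq CT$. Define
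$$\beta_k=\sum_{j<k}S_-^{k-1-j}E_-y_j-\sum_{j\geq k}S_+^{k-1-j}E_+y_j.$$
Then $\beta_{k+1}=S\beta_k+y_k$ and $\|\beta_k\|\leq CT\mu^k$. Thus the $\beta_k$ are the values at $t_k$ of a solution $\beta$ of $(\partial_t-L)\beta=f$, which is linear in $f$ and satisfies
\begin{equation}\label{inner}
|\beta|\leq CT|t|^{-1/4}\rho^{\gamma+1}\qquad\text{on }N\times[-1,0).
\end{equation}

We improve this away from the tip. For $l\in\{\gamma,\nu\}$, let $w_l=r^{2l}+Atr^{2l-2}$. Where $\rho=r$,
$$(\Box-C_0r^{-2})w_l\geq\left(A-C_1-C_1A|t|r^{-2}\right)r^{2l-2}.$$
Take $A=2C_1$ and $R'\geq\max\{R,\sqrt{2A}\}$. On $\Omega=\{r\geq R'\sqrt{|t|}\}$, each $w_l$ is a supersolution and $w_l\geq\frac12r^{2l}$. Outside $\Omega$ and on its lateral boundary, \eqref{inner} gives $|\beta|\leq CT\rho^\gamma$. At $t=-1$ it gives $|\beta|\leq CT\rho^\nu$. Also $r^2|f|^2\leq Cr^{2\gamma}$ on $\Omega$. By \eqref{sub} and the maximum principle for functions of polynomial growth,
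$$|\beta|^2\leq CT^2(w_\gamma+w_\nu)+C(t+T)^+w_\gamma\qquad\text{on }\Omega.$$
Hence $|\beta|\leq C\sqrt T\rho^\gamma$ on $\{r\leq10\}\times[-1,0)$. The equation is homogeneous before $t=-T$, so interior estimates control $\beta(-T)$. The local form of \eqref{schauder} then gives $\|\beta\|_{2;\gamma}\leq C$ on $\{r\leq8\}\times I$.

{\it Step 3.} Now let $f$ be defined on $M\times I$ with $\|f\|_{0;\nu}\leq1$. Let $\beta_{\rm in}$ be the solution from Step 2 for $\chi_4f$. Choose an elliptic operator $L'$ with scalar symbol and smooth coefficients on $M\times[-T_0,0]$ which equals $L$ for $r\geq1$. Let $\beta_{\rm out}$ solve $(\partial_t-L')\beta_{\rm out}=(1-\chi_4)f$ with $\beta_{\rm out}(-T)=0$. Put
$$\mathcal P_0f=\chi_6\beta_{\rm in}+(1-\chi_2)\beta_{\rm out}.$$
Then $\|\mathcal P_0f\|_{2;\gamma}\leq C$ and
$$(\partial_t-L)\mathcal P_0f-f=-[L,\chi_6]\beta_{\rm in}+[L,\chi_2]\beta_{\rm out}.$$
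The commutators have order one and are supported in $\{2\leq r\leq7\}$. Near this set, both forms are $O(\sqrt T)$ in $C^0$ and bounded in the parabolic $C^{2,\alpha}$ norm. By interpolation, their spatial $C^2$ norms tend to zero with $T$, and their gradients are uniformly $\frac12$-H\"older in time. So $(\partial_t-L)\mathcal P_0$ tends to the identity in operator norm as $T\to0$. We take $\mathcal P=\mathcal P_0\left((\partial_t-L)\mathcal P_0\right)^{-1}$.
\end{proof}

\section{Main Theorems}\label{section5}

In this section, we first find the expanders, then solve \eqref{gauge}, and finally construct the compact examples.

\begin{proof}[\bf Proof of Theorem \ref{thm1.1}]
By symmetry, let $i=1$. An invariant AC expander on $N_1$ is given by Lemma \ref{lem3.1}, and we may assume $\lambda=1$ and $p\geq0$. Since $q_3'=a_3\to\infty$, we have $(b,p)\in U$. So $c_1<c_2$ by Lemma \ref{lem3.3}.

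Conversely, we may assume $c_1<c_2$ and $c_3\leq c_2$. Put $\bar\ell_j=c_j^2/c_2^2$ and $\bar\Pi=\bar\ell_1\bar\ell_3$. By Lemma \ref{lem3.4}, we can choose $b_0>0$ such that $\ell_1>\bar\ell_1$ on $U\cap\{b=b_0\}$. We can then choose $\Lambda>0$ such that $\Pi_*<\bar\Pi$ on $\{b+p=b_0+\Lambda\}$. Let
$$(b,p)=\left(b_0+\Lambda x(1-y),\ \Lambda xy\right),\qquad(x,y)\in[0,1]^2.$$
On $\{x=0\}$ we have $\Pi_*=\ell_1(b_0,0)>\bar\Pi$, and on $\{x=1\}$ we have $\Pi_*<\bar\Pi$. The compact set $\{\Pi_*=\bar\Pi\}$ separates these two sides of the square. Therefore it contains a connected set meeting both $\{y=0\}$ and $\{y=1\}$.

On this connected set, $\ell_1$ is defined and continuous. Where $y=0$ we have $\ell_3=1$, so $\ell_1=\bar\Pi\leq\bar\ell_1$. Where $y=1$ we have $\ell_1>\bar\ell_1$. Hence $\ell_1=\bar\ell_1$ at some point, and there $\ell_3=\bar\ell_3$. Lemma \ref{lem3.3} gives the required expander.
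\end{proof}

\begin{theorem}\label{thm5.1}
Let $(M_0,\varphi_0)$, $N$, $M$ and $\gamma$ be as in Section \ref{section4}, and let $\delta>0$ be small enough. Consider smooth $2$-forms $\beta_0$ on $M_0^\circ$ with $\|\beta_0\|_{2;\gamma}\leq\delta$.
\begin{itemize}
\item[(a)] If $N$ is an expander, then for every such $\beta_0$ there is a Laplacian flow on $M\times(0,T]$ attaining $(M_0,\varphi_0+d\beta_0)$.
\item[(b)] If $N$ is a shrinker, then for some such $\beta_0$ there is a Laplacian flow on $M\times[-T,0)$ attaining $(M_0,\varphi_0+d\beta_0)$.
\end{itemize}
In both cases, $|t|^{-3/2}\varphi(t)$ converges to $(N,\varphi_N)$ in the pointed smooth sense as $t\to0$.
\end{theorem}

\begin{proof}
The form $e$ is smooth, supported in $\{r\geq8\}$, and zero at $t=0$. So $\|e\|_{0;\gamma+1}\leq C\sqrt T$.

In case (b), let $\mathcal T\beta=\mathcal P(F(\beta)+e)$. In case (a), fix $t_0\in(0,T)$ and cut off $\beta_0$ between $r=R\sqrt{t_0}$ and $r=2R\sqrt{t_0}$, so that it vanishes near the tip. This gives a smooth form on $M$ of norm at most $C\delta$. Let $\mathcal T\beta$ be the solution of $(\partial_t-L)\mathcal T\beta=F(\beta)+e$ with this value at $t_0$. By Lemmas \ref{lem4.1}--\ref{lem4.3},
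$$\|\mathcal T\beta\|_{2;\gamma}\leq K+C\|\beta\|_{2;\gamma}^2,$$
where $K=C(\delta+\sqrt T)$ in case (a) and $K=C\sqrt T$ in case (b). For small $K$, \eqref{quad} shows that $\mathcal T$ is a contraction of the ball of radius $2K$. Its fixed point $\beta$ solves \eqref{gauge}, and
\begin{equation}\label{close}
|d\beta|\leq CK\rho^{\gamma-1}.
\end{equation}

Thus $\tilde\varphi=\hat\varphi+d\beta$ is positive. Equation \eqref{gauge} is quasilinear, with principal part close to $\triangle$. So Schauder estimates give bounds for all higher derivatives in the interior, and also up to the initial time where the initial value has such bounds.

In case (a), these bounds are uniform in $t_0$ on compact subsets of $M\times(0,T]$, and on $Z\times[t_0,T]$ for each compact $Z\subset M_0^\circ$. We pass to a subsequential limit as $t_0\to0$. The limit is smooth on $M_0^\circ$ up to $t=0$, with value $\beta_0$. In case (b), $\beta$ extends smoothly to $M_0^\circ\times\{0\}$, and we define $\beta_0=\beta(0)$. Then $\|\beta_0\|_{2;\gamma}\leq C\sqrt T\leq\delta$ for small $T$. In this case we then restrict the solution to half of the time interval and rename $T$.

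In both cases, $\tilde\varphi(t)\to\varphi_0+d\beta_0$ in $C^\infty_{\rm loc}(M_0^\circ)$. By \eqref{close}, the set $\{r\leq\varepsilon\}$ has diameter at most $C(\varepsilon+\sqrt{|t|})$, so we also have Gromov--Hausdorff convergence. By \eqref{close} and interior estimates, $|t|^{-3/2}(\Phi_t^{-1})^*\tilde\varphi(t)\to\varphi_N$ in $C^\infty_{\rm loc}(N)$.

Finally, let $\partial_t\Psi_t=-V\circ\Psi_t$ with $\Psi_{\pm T}={\rm id}$. By \eqref{deturck}, $\varphi(t)=\Psi_t^*\tilde\varphi(t)$ solves \eqref{flow}. The field $V$ is smooth up to $t=0$ on $M_0^\circ$. Let $j(x)$ be the position at time $\pm T$ of the integral curve of $-V$ which starts from $x\in M_0^\circ$ at time $0$. Then $j$ is an open embedding, and $\Psi_t\circ j\to{\rm id}$ in $C^\infty_{\rm loc}$. Hence $j^*\varphi(t)\to\varphi_0+d\beta_0$.
\end{proof}

We now need a compact conifold. A $4$-dimensional submanifold $\Sigma$ is {\it coassociative} if $\varphi$ pulls back to zero on it. It is oriented so that $n\mapsto n\lrcorner\varphi$ identifies its normal bundle with $\Lambda^2_+\Sigma$. The orbifold in the next proof is a variant of the examples of Joyce and Karigiannis \cite{JK21}.

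\begin{lemma}\label{lem5.2}
There is a compact $7$-manifold $M_1$ with a closed $G_2$-structure and a coassociative submanifold $\Sigma\cong\overline{\CP}{}^2$ which is a retract of $M_1$.
\end{lemma}

\begin{proof}
Let $Q=\{z_0^2=z_1^2+z_2^2+z_3^2\}\subset\CP^3$. Choose a real quartic $G$, positive on $\R^4\setminus\{0\}$, which cuts out a smooth curve in $Q$. The double cover $S=\{w^2=G\}$ of $Q$ is a K3 surface. Let $\iota_1$ be the deck transformation and $\iota_2$ complex conjugation. They generate $\Gamma=\mathbb Z_2^2$. Since $G$ is positive at real points, their fixed surfaces are disjoint and $\iota_1\iota_2$ has no fixed point.

Let $\kappa_1$ be the Ricci-flat K\"ahler form in the pull-back of the hyperplane class \cite{Yau78}, and let $\kappa_2+i\kappa_3$ be a normalized holomorphic $2$-form. By uniqueness of $\kappa_1$, and for a suitable phase, $\iota_1$ and $\iota_2$ act on $(\kappa_1,\kappa_2,\kappa_3)$ with the signs $(+,-,-)$ and $(-,+,-)$. Let them act on $T^3=\R^3/\mathbb Z^3$ with the same signs. Then $\Gamma$ preserves the torsion-free structure
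$$\varphi=dx^{123}+dx^1\wedge\kappa_1+dx^2\wedge\kappa_2-dx^3\wedge\kappa_3$$
on $T^3\times S$. The quotient has two disjoint singular sets, one for each $\iota_a$.

Fix $a\in\{1,2\}$. Write $T^3\times S=S^1\times Y$, where $x^a$ is the coordinate on $S^1$. Then $\varphi=dx^a\wedge\omega+{\rm Re}\,\Omega$ for a Calabi--Yau structure on $Y$ preserved by $\iota_a$. Let $\tilde Y$ be the blow-up of $Y/\iota_a$ along its curves of $A_1$-singularities, with exceptional divisor $E$. The form $\Omega$ extends to $\tilde Y$ without zeros. Add to $\omega$ a small curvature form of $\mathcal O(-E)$, supported near $E$ and positive on the exceptional curves. The sum is a K\"ahler current with continuous local potentials, smooth off $E$. Richberg's regularization \cite{Ric68} near $E$ turns it into a K\"ahler form $\tilde\omega$ which equals $\omega$ outside a small neighbourhood of $E$.

The other generator $\iota$ of $\Gamma$ acts antiholomorphically on $\tilde Y$, freely near $E$, and it reverses $x^a$. Replace $\tilde\omega$ by $\frac12(\tilde\omega-\iota^*\tilde\omega)$. Then $dx^a\wedge\tilde\omega+{\rm Re}\,\Omega$ is closed, positive and $\iota$-invariant. Making this modification near both singular sets, we obtain $M_1$.

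Let $\Sigma$ be the proper transform of $(\{0\}\times S)/\Gamma$. Near a singular set, take holomorphic coordinates on $Y$ with $\iota_a(y_1,y_2,y_3)=(-y_1,-y_2,y_3)$ and $\{0\}\times S=\{y_1=0\}$. In the chart $(y_1/y_2,y_2^2,y_3)$ of $\tilde Y$, we have $\Sigma=\{x^a=0,\ y_1/y_2=0\}$. Hence $\Sigma$ is smooth and coassociative, and it is the branched quotient $S/\Gamma$, oriented as $S$ is. The projection $M_1\to S/\Gamma$ is a retraction onto $\Sigma$.

Finally, $Q\cong\CP^1\times\CP^1$, and conjugation acts by $(z,z')\mapsto(\bar z',\bar z)$. In the coordinates $(z,\bar z')$ this exchanges the factors. So $S/\Gamma$ is ${\rm Sym}^2\CP^1=\CP^2$ with the opposite orientation.
\end{proof}

\begin{lemma}\label{lem5.3}
For every invariant closed cone $\cC$, there is an exactly conical closed $G_2$-conifold $M_0$ with cone $\cC$ whose resolution by $N_1$ is $M_1$. The resolutions $M_i$ by $N_i$ do not depend on $\cC$, and
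$$b_2(M_1)=b_2(M_2)+1=b_2(M_3)+1.$$
\end{lemma}

\begin{proof}
Fix an invariant closed structure $\varphi_N$ on $N_1$, for instance the shrinker. Its zero section is coassociative, since $\CP^2$ has no nonzero invariant $3$-form. Its normal bundle is $\Lambda^2_-\CP^2\not\cong\Lambda^2_+\CP^2$, so it is oriented as $\overline{\CP}{}^2$. We identify it with $\Sigma$.

We first make $\varphi$ equal to $\varphi_N$ near $\Sigma$. This is an instance of Gromov's local flexibility; compare \cite{BH22}. Write $TM_1|_\Sigma=T\Sigma\oplus\mathcal N$ orthogonally. A positive form on this bundle, for which $T\Sigma$ is coassociative and orthogonal to $\mathcal N$, amounts to a metric $g$ on $\Sigma$ and an isomorphism $\mathcal N\cong\Lambda^2_{+,g}\Sigma$. Join the metrics induced by $\varphi$ and $\varphi_N$ by a path, and extend the isomorphism along the path. The final isomorphism identifies tubular neighbourhoods of $\Sigma$ in $M_1$ and in $N_1$. We obtain a smooth path of $3$-forms $\psi_x$, $x\in[0,1]$, from $\varphi$ to $\varphi_N$ on this neighbourhood, each positive along $\Sigma$ and pulling back to zero on $\Sigma$.

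Let $\mathcal H$ be the radial homotopy operator and $\beta_x=\mathcal H\psi_x$. Then $\psi_x=d\beta_x+\mathcal Hd\psi_x$, and forms in the image of $\mathcal H$ vanish at points of $\Sigma$. So $d\beta_x$ is a path of closed $G_2$-structures near $\Sigma$ from $\varphi$ to $\varphi_N$. If $\chi$ is a cutoff at any small distance scale from $\Sigma$, then
$$|d(\chi(\beta_{x'}-\beta_x))|\leq C|x'-x|,$$
with $C$ independent of the scale. Suppose that a closed structure on $M_1$ equals $d\beta_x$ near $\Sigma$, and that $|x'-x|$ is below a uniform constant. Adding this exact form at a small scale gives a closed structure equal to $d\beta_{x'}$ near $\Sigma$. After finitely many steps we reach $\varphi_N$.

Near $\Sigma$ the structure is now $d\sum P_i(s)\omega_i$, with $P_i=\int_0^sa_i$. Any functions with $P_i>0$ and $P_i'>0$ define a closed $G_2$-structure by this formula, since a change of the variable $s$ brings it into the form \eqref{ansatz}. We modify $P_i$ on a small interval $(0,\varepsilon)$, keeping $P_i'>0$, so that $P_i=\frac13c_i^2s^3$ near $0$. After scaling, this gives the conifold, with $M_0^\circ=M_1\setminus\Sigma$.

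Let $W$ be the complement of a tubular neighbourhood of $\Sigma$, so that $\partial W=\F$. We use real coefficients. Let $J$ be the image of $H^2(W)\to H^2(\F)=\R^2$, and let $k$ be the dimension of its kernel. The groups $H^2(N_i)$ inject onto three distinct lines $J_i\subset H^2(\F)$. Since $H^1(\F)=0$, the Mayer--Vietoris sequence gives
$$b_2(M_i)=k+\dim(J\cap J_i).$$
As $\Sigma$ is a retract, $H^2(M_1)\to H^2(\Sigma)$ is onto, so $J_1\subset J$. For the same reason, the map
$$H^3(M_1,W)\cong H_4(\Sigma)\longrightarrow H_4(M_1)\cong H^3(M_1)$$
is injective. So $H^2(M_1)\to H^2(W)$ is onto, and $J\subset J_1$. Thus $J=J_1$, and the formula for the Betti numbers follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1.2}]
Fix $i$, and let $\cC$ be the cone with $c_i=1$ and $c_k=\frac12$ for $k\neq i$. It is the asymptotic cone of the shrinker on $N_i$. By Theorem \ref{thm1.1}, it is also the asymptotic cone of an expander on each $N_k$, $k\neq i$. Let $(M_0,\varphi_0)$ be the conifold of Lemma \ref{lem5.3}.

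Choose $\gamma$ large, and then $\delta$ small, so that Theorem \ref{thm5.1} applies to all three solitons. Part (b) gives a form $\beta_0$ with $\|\beta_0\|_{2;\gamma}\leq\delta$ and a flow on $M_i$, for $t<0$, attaining $(M_0,\varphi_0+d\beta_0)$. Part (a), applied to this $\beta_0$, gives flows on both $M_k$, for $t>0$, attaining the same conifold. The blow-up limits are given by Theorem \ref{thm5.1}, and the Betti numbers by Lemma \ref{lem5.3}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK22}
S. Angenent, D. Knopf.
\textit{Ricci solitons, conical singularities, and nonuniqueness.}
Geom. Funct. Anal. {\bf 32} (2022), 411--489.

\bibitem{AW02}
M. Atiyah, E. Witten.
\textit{M-theory dynamics on a manifold of $G_2$ holonomy.}
Adv. Theor. Math. Phys. {\bf 6} (2002), 1--106.

\bibitem{BH22}
C. B\"ar, B. Hanke.
\textit{Local flexibility for open partial differential relations.}
Comm. Pure Appl. Math. {\bf 75} (2022), 1377--1415.

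\bibitem{Bry06}
R. Bryant.
\textit{Some remarks on $G_2$-structures.}
Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109, 2006.

\bibitem{BX11}
R. Bryant, F. Xu.
\textit{Laplacian flow for closed $G_2$-structures: short time behavior.}
arXiv:1101.2004.

\bibitem{CS02}
R. Cleyton, A. Swann.
\textit{Cohomogeneity-one $G_2$-structures.}
J. Geom. Phys. {\bf 44} (2002), 202--220.

\bibitem{FIK03}
M. Feldman, T. Ilmanen, D. Knopf.
\textit{Rotationally symmetric shrinking and expanding gradient K\"ahler--Ricci solitons.}
J. Differential Geom. {\bf 65} (2003), 169--209.

\bibitem{FH17}
L. Foscolo, M. Haskins.
\textit{New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$.}
Ann. of Math. (2) {\bf 185} (2017), 59--130.

\bibitem{GS18}
P. Gianniotis, F. Schulze.
\textit{Ricci flow from spaces with isolated conical singularities.}
Geom. Topol. {\bf 22} (2018), 3925--3977.

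\bibitem{HJN}
M. Haskins, R. Juneman, J. Nordstr\"om.
\textit{${\rm Sp}(2)$-invariant expanders and shrinkers in Laplacian flow.}
arXiv:2501.05437.

\bibitem{HN}
M. Haskins, J. Nordstr\"om.
\textit{Cohomogeneity-one solitons in Laplacian flow: local, smoothly-closing and steady solitons.}
arXiv:2112.09095.

\bibitem{Hit00}
N. Hitchin.
\textit{The geometry of three-forms in six dimensions.}
J. Differential Geom. {\bf 55} (2000), 547--576.

\bibitem{JK21}
D. Joyce, S. Karigiannis.
\textit{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces.}
J. Differential Geom. {\bf 117} (2021), 255--343.

\bibitem{Kha26}
I. Khan.
\textit{$G_2$-Laplacian flow on complete asymptotically conical manifolds.}
arXiv:2608.26042.

\bibitem{KL12}
H. Koch, T. Lamm.
\textit{Geometric flows with rough initial data.}
Asian J. Math. {\bf 16} (2012), 209--235.

\bibitem{LSU}
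O. Lady\v zenskaja, V. Solonnikov, N. Ural'ceva.
\textit{Linear and quasilinear equations of parabolic type.}
American Mathematical Society, 1968.

\bibitem{LL26}
C. Li, Y. Li.
\textit{$C^0$ stability of torsion-free $G_2$ structures along the Laplacian flow.}
arXiv:2611.26144.

\bibitem{LW17}
J. Lotay, Y. Wei.
\textit{Laplacian flow for closed $G_2$ structures: Shi-type estimates, uniqueness and compactness.}
Geom. Funct. Anal. {\bf 27} (2017), 165--233.

\bibitem{LW19}
J. Lotay, Y. Wei.
\textit{Stability of torsion-free $G_2$ structures along the Laplacian flow.}
J. Differential Geom. {\bf 111} (2019), 495--526.

\bibitem{Ric68}
R. Richberg.
\textit{Stetige streng pseudokonvexe Funktionen.}
Math. Ann. {\bf 175} (1968), 257--286.

\bibitem{Sto22}
M. Stolarski.
\textit{Closed Ricci flows with singularities modeled on asymptotically conical shrinkers.}
arXiv:2202.03386.

\bibitem{Yau78}
S.-T. Yau.
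\textit{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I.}
Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\end{thebibliography}
\end{document}
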